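\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hl}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\xra}{\xrightarrow}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title{Notes on the Poincar\'e lemma for the compatibility complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Spencer's problem on the local exactness of the compatibility
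complex of an elliptic linear system with smooth coefficients. In $n$
independent variables the complex is locally exact in every positive
degree $q$ with $2q+1\ge n$. For every other positive degree we
construct an involutive elliptic system of first order for which
exactness fails. Thus Spencer's conjecture is true for $n\le3$ and
false for $n\ge4$. Two examples show what the failure means for formal
solutions and for conservation laws.
\end{abstract}

\maketitle

\section*{Introduction}

Let
\begin{equation*}
\Delta u=f \tag{$*$}
\end{equation*}
be a system of linear partial differential equations in $n$ independent
variables with $C^\infty$ coefficients. If the system is
overdetermined, $f$ has to satisfy differential conditions
$\Delta_1f=0$. These conditions obey identities of their own, and so
on. The resulting sequence of operators is the \emph{compatibility
complex} of $\Delta$. Its cohomology is the horizontal cohomology with
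coefficients in the module of formal solutions of $\Delta$, also known
as the Spencer cohomology. Verbovetsky \cite{Verb} used this
identification to express the first term of the Vinogradov
$\mathcal C$-spectral sequence through the compatibility complex and
its adjoint. The formal theory stops there. The complex is exact on
formal power series, but its cohomology on smooth functions remains to
be found. One says that the \emph{Poincar\'e lemma} holds in degree
$q\ge1$ if the complex is exact in that degree on germs of smooth
functions. For $q=1$ this means that the conditions $\Delta_1f=0$
suffice for the local solvability of \thetag{$*$}.

The Poincar\'e lemma holds for constant coefficients, by the theorem of
Ehrenpreis and Malgrange \cite{Ehr}. For variable coefficients it fails
in general, as Lewy's equation shows \cite{Lewy}. Spencer conjectured
that it holds whenever $\Delta$ is formally integrable and
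\emph{elliptic}; see \cite{Spencer}, \cite[Ch.~X]{BCGGG}, and
\cite{Tark}. This is known for analytic coefficients \cite{Spencer} and
for systems satisfying the $\delta$-estimate \cite{MacK}. To our
knowledge, the general case has remained open.

In this paper we find all degrees in which the conjecture is valid.
\emph{The Poincar\'e lemma holds in degree $q\ge1$ for all formally
integrable elliptic systems in $n$ variables if and only if
$2q+1\ge n$} (Theorems \ref{thm:van} and \ref{thm:non}). It also holds
in the degrees $q\ge e$, where $e$ is the dimension of the complex
characteristic cone, and this bound is sharp as well. In particular,
already for $n=4$ there are elliptic systems \thetag{$*$} that satisfy
all compatibility conditions and have no local solution. The related
assertion that formal integrability and ellipticity guarantee solutions
with prescribed jets is likewise true for linear systems when $n\le3$
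and false when $n=4$.

The method is as follows. On a small scale the complex is close to one
with constant coefficients, so it is enough to solve the latter on a
fixed domain with no loss in the estimates. We do this on a very flat
polyhedron, where commutative algebra reduces the problem to one
elliptic equation and a chain of Cauchy problems. The counterexamples
use an additional holomorphic variable $w$. On the Taylor coefficients
in $w$ the operator $w\,\p/\p w$ acts as multiplication by arbitrarily
large integers. It can therefore magnify a smooth coefficient, flat at
a point, into any prescribed potential on a tiny disc near that point.
This turns a failure of unique continuation into a failure of local
solvability.

Several tools are borrowed. The failure of unique continuation that we
need is due to Pli\'s \cite{Plis}; see also P.~Cohen's method in
\cite[\S13.6]{Horm}. Lemma \ref{lem:plis} is a version of Pli\'s's
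construction, included with proof because we require a constant
principal part together with compact support. Placing obstructions on a
sequence of shrinking sets is familiar from Nirenberg's example
\cite{Nir}. The Cauchy problems are solved by Nagumo's weighted
estimates \cite{Walter}, the kernels in Lemma \ref{lem:ell} come from
Stein's extension operator \cite{Stein}, and the stability of exact
Banach complexes is classical \cite{Taylor}.

Section \ref{sec:cc} fixes the terminology. Section \ref{sec:cp}
contains the analysis of operators with constant principal part. In
Section \ref{sec:appl} we prove the main theorems and work out the two
examples.

\section{Compatibility complex}\label{sec:cc}

\subsection{Local cohomology}
All questions are local, so we work on an open subset of $\R^n$.
Functions are complex valued. A real system may be complexified, and a
complex one may be regarded as a real system of twice the size. Let
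$P_i$ be the module of smooth $\C^{l_i}$-valued functions, and let
\begin{equation}\label{eq:cc}
P_0\xra{\Delta_0}P_1\xra{\Delta_1}P_2\xra{\Delta_2}\dotsb
\end{equation}
be a finite complex of linear differential operators with smooth
coefficients, $\Delta_i$ being of order $k_i$. Put
$S=\C[\xi_1,\dots,\xi_n]$. At a point $x$ the symbol
$\sigma(\Delta_i)$ is a matrix of homogeneous polynomials of degree
$k_i$.

\begin{definition}
We call \eqref{eq:cc} a \emph{compatibility complex} if at every point
$x$ the symbols, acting on rows, give an exact sequence
\begin{equation}\label{eq:res}
\dotsb\xra{}S^{l_2}\xra{\sigma(\Delta_1)}S^{l_1}
\xra{\sigma(\Delta_0)}S^{l_0}\xra{}M_x\xra{}0 .
\end{equation}
The support $Z_x\subset\C^n$ of the cokernel $M_x$ is the
\emph{characteristic cone}. It consists of the covectors at which
$\sigma(\Delta_0)$ is not injective. The complex is \emph{elliptic} if
$Z_x$ contains no nonzero real point for any $x$.
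\end{definition}

Condition \eqref{eq:res} is the dual form of the exactness of the
symbol sequences in \cite[\S2.3]{Verb}. It implies that \eqref{eq:cc}
is formally exact and that $\Delta_0$ is formally integrable.
Conversely, a formally integrable operator becomes involutive after
prolongation and then has such a complex. The cohomology
$\Hl^q_x$ of \eqref{eq:cc} on germs of smooth functions at $x$ is the
Spencer cohomology of the system and does not depend on these choices
\cite{Gold,Spencer}.

\begin{lemma}\label{lem:reg}
Let \eqref{eq:cc} be an elliptic compatibility complex. If a smooth $f$
equals $\Delta_{q-1}u$ near $x$ for a distribution $u$, then $u$ can be
chosen smooth.
\end{lemma}

\begin{proof}
By \eqref{eq:res}, the symbol sequence is exact at every nonzero real
covector. Hence the complex has a properly supported parametrix
\cite{Tark}: $u=\Delta_{q-2}G'u+G''\Delta_{q-1}u+G'''u$, with $G'$,
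$G''$ pseudodifferential and $G'''$ smoothing (the first term is absent
for $q=1$). So $u$ may be replaced by $G''f+G'''u$.
\end{proof}

\subsection{Koszul complexes}
Commuting operators $\nabla_1,\dots,\nabla_c$ on vector-valued
functions define a Koszul complex, with differential
$\sum_a\mathbf e_a\wedge\nabla_a$ and first operator
$u\mapsto(\nabla_1u,\dots,\nabla_cu)$. All our examples are of this
kind. Let $n\ge2q+2$, and take coordinates $z_1,\dots,z_q,w\in\C$ and
$y_1,\dots,y_{n-2q-2}\in\R$ on $\R^n$. Put
\begin{equation}\label{eq:kos}
\begin{gathered}
\nabla_a=\p_{\bar z_a}+N_a\p_{z_a}+A_a\p_w+B_a\quad(1\le a\le q),\\
\nabla_{q+1}=\p_{\bar w},\qquad\nabla_{q+1+b}=\p_{y_b},
\end{gathered}
\end{equation}
where $N_a$ are constant nilpotent matrices and $A_a$, $B_a$ are smooth
matrix functions.

\begin{lemma}\label{lem:kos}
If the operators \eqref{eq:kos} commute, then their Koszul complex is
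an elliptic compatibility complex. Its first operator is involutive,
and $\dim Z_x=q+1$.
\end{lemma}

\begin{proof}
The symbols have the form $\eta_a+T_a$. Here the $\eta_a$ are the
symbols of $\p_{\bar z_a}$, $\p_{\bar w}$, $\p_{y_b}$, and the $T_a$
are commuting matrices of linear forms in the remaining $q+1$
variables. Factoring out $\eta_a+T_a$ eliminates the variable $\eta_a$
and leaves a free module over the ring of the other variables. Thus the
symbols form a regular sequence, which gives \eqref{eq:res}, and $M_x$
is free of finite rank over a polynomial ring in $q+1$ variables. The
resolution is linear, and this is equivalent to the vanishing of the
Spencer $\delta$-cohomology that defines involutiveness.

Take a nonzero real covector. If its $w$-part or $y$-part is nonzero,
the symbol of some $\nabla_a$ with $a>q$ is invertible. Otherwise some
$z_a$-part is nonzero, and $\sigma(\nabla_a)$ is a nonzero scalar plus
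a nilpotent matrix.
\end{proof}

\section{Operators with constant principal part}\label{sec:cp}

\subsection{Weighted spaces}
Given positive numbers $\rho_1,\dots,\rho_n$, put
\[\norm x=\sum_i\abs{x_i}/\rho_i,\qquad\Omega=\{\,x:\norm x<1\,\},
\qquad d(x)=1-\norm x.\]
For an integer $a$ and a noninteger $\kappa>0$, let $X^a_\kappa$ be the
Banach space of functions $u$ on $\Omega$ for which the functions
\[x'\mapsto d(x)^a\,u(x+d(x)x'),\qquad x\in\Omega,\]
are bounded in the H\"older space $C^\kappa(\{\norm{x'}\le\frac12\})$.
The intersection $X^a=\bigcap_\kappa X^a_\kappa$ consists of the smooth
functions with $\abs{\p^\alpha u}\le C_\alpha d^{-a-\abs\alpha}$ for
all $\alpha$. The sum $X=\bigoplus_aX^a$ is a graded $S$-module, with
$\xi_i$ acting as $\p_i$. We identify polynomials with operators in
this way.

\begin{lemma}\label{lem:ell}
Let $Q$ be a homogeneous operator of order $r\ge1$ with constant
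coefficients in the variables $y=(x_1,\dots,x_m)$, elliptic in these
variables. Let $a>r$. Then $Q\colon X^{a-r}\to X^a$ is onto. If $m=n$,
then $Q\colon X^{a-r}_{\kappa+r}\to X^a_\kappa$ is onto as well.
\end{lemma}

\begin{proof}
Take a Whitney partition of unity $\{\chi_\iota\}$ on $\Omega$. Thus
$\chi_\iota$ is supported in the ball $\norm{x-x_\iota}<d_\iota/2$,
where $d_\iota=d(x_\iota)$, one has
$\abs{\p^\alpha\chi_\iota}\le C_\alpha d_\iota^{-\abs\alpha}$, and the
centres with $\delta\le d_\iota<2\delta$ are $c\delta$-separated. For
each $\iota$ choose signs such that
$\ell(x)=\sum\pm x_i/\rho_i$ satisfies $\ell(x_\iota)=1-d_\iota$. Then
$\ell<1$ on $\Omega$ and $\ell>1-\frac32d_\iota$ on $\supp\chi_\iota$.

There is a Schwartz function on $\R$ supported in $[1,\infty)$, with
integral $1$ and with all higher moments equal to zero. Indeed, a
rapidly decreasing continuous function with these properties is given
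in \cite[Ch.~VI, \S3.2]{Stein}, and a smooth average of its dilations
is a Schwartz function. Taking products of rescaled copies, we get a
Schwartz function $\psi$ on $\R^m$, supported in
$\{\ell(y,0)\ge2\}$, such that $1-\hat\psi$ is flat at the origin. Then
$(1-\hat\psi(\xi))/Q(i\xi)$ is a smooth symbol of order $-r$. Its
inverse Fourier transform $G$ is integrable and rapidly decreasing at
infinity, and $QG=\delta_0-\psi$. Only finitely many pairs $(\psi,G)$
are needed, one for each choice of signs.

Given $f\in X^a$, let $u_\iota$ be the convolution, in the variables
$y$, of $\chi_\iota f$ with $d_\iota^{r-m}G(y/d_\iota)$. The difference
$Qu_\iota-\chi_\iota f$ is supported in $\{\ell\ge1\}$, so
$Qu_\iota=\chi_\iota f$ on $\Omega$. Letting the derivatives fall on
$\chi_\iota f$, we obtain for every $L$
\[\abs{\p^\alpha u_\iota(x)}\le C_{\alpha,L}\,d_\iota^{-b}
\bigl(1+\norm{x-x_\iota}/d_\iota\bigr)^{-L},\qquad
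b=a-r+\abs\alpha>0.\]
Group the terms according to the dyadic number $\delta$ with
$\delta\le d_\iota<2\delta$. The sum of
$(1+\norm{x-x_\iota}/d_\iota)^{-n-1}$ over one group is bounded, and
$1+\norm{x-x_\iota}/d_\iota\ge d(x)/d_\iota$. So a group contributes at
most $C\delta^{-b}\min(1,\delta/d(x))^{L-n-1}$. For $L>b+n+1$ the sum
over $\delta$ is $O(d(x)^{-b})$. Hence $u=\sum u_\iota$ belongs to
$X^{a-r}$, and $Qu=f$.

If $m=n$ and $f\in X^a_\kappa$, the estimate with $\alpha=0$ still
gives $\abs u\le Cd^{r-a}$. The interior Schauder estimates for $Q$
then show that $u\in X^{a-r}_{\kappa+r}$.
\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $Q$ be as in Lemma \ref{lem:ell}, let $i>m$, and let
\[R=\p_i^k+\sum_{j<k}R_j(\p_y)\,\p_i^j\]
be homogeneous of order $k\ge1$. Suppose that $\rho_i$ is small enough,
depending only on $Q$, $R$, and $\rho_1,\dots,\rho_m$. Then for $a>k$
and every $f\in X^a$ with $Qf=0$ there is $u\in X^{a-k}$ with $Ru=f$
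and with the following property: every operator with constant
coefficients that does not contain $\p_i$ and annihilates $f$ also
annihilates $u$.
\end{lemma}

\begin{proof}
Write $\abs v_b=\sup d^b\abs v$, and let $J$ be integration with
respect to $x_i$ from $x_i=0$. It commutes with $\p_l$ for $l\ne i$,
and
\[\abs{Jv}_{b-1}\le\frac{\rho_i}{b-1}\,\abs v_b\qquad(b>1).\]
Let $Qv=0$. The interior estimate for $Q$ on the $y$-ball of radius
$d(x)/(b+1)$ about $x$ gives, for $l\le m$ and $b>0$,
\[\abs{\p_lv}_{b+1}\le C(b+1)\abs v_b,\]
where $C$ depends only on $Q$ and $\rho_1,\dots,\rho_m$. Therefore
$\abs{\p_lJv}_b\le2C\rho_i\abs v_b$ for all $b\ge2$.

We have $RJ^k=1+T$, where $T=\sum_jR_j(\p_y)J^{k-j}$ is a polynomial
without constant term in the operators $\p_lJ$, $l\le m$. For small
$\rho_i$ it follows that $\abs{Tv}_b\le\frac12\abs v_b$ on $\ker Q$,
simultaneously for all $b\ge2$. Put
\[u=J^k\sum_{h\ge0}(-T)^hf.\]
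If $\gamma$ is a multi-index with $\gamma_i=0$, the series may be
differentiated term by term, since $\p^\gamma f\in\ker Q$ and
$\abs{\p^\gamma f}_{a+\abs\gamma}<\infty$. This gives
$\abs{\p_i^j\p^\gamma u}_{a-k+j+\abs\gamma}<\infty$ for $j\le k$, the
equation $Ru=f$, and the last assertion of the lemma. The estimates for
$j>k$ follow by induction from $Ru=f$.
\end{proof}

\subsection{Complexes with constant coefficients}
Let $\Delta^0_i$ be homogeneous operators with constant coefficients
that form an elliptic compatibility complex. Denote its module by $M$
and its characteristic cone by $Z$. Put $o_i=k_0+\dots+k_{i-1}$.

\begin{proposition}\label{prop:const}
Let $q\ge1$, and suppose that $2q+1\ge n$ or $q\ge\dim Z$. One can
choose real linear coordinates and numbers $\rho_1,\dots,\rho_n$ so
that, for all large $a$ and all noninteger $\kappa>o_{q+2}$, the
complex of Banach spaces
\[Y_{q-1}\xra{\Delta^0_{q-1}}Y_q\xra{\Delta^0_q}Y_{q+1}
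\xra{\Delta^0_{q+1}}Y_{q+2},\qquad
Y_i=\bigl(X^{a+o_i}_{\kappa-o_i}\bigr)^{l_i},\]
is exact at $Y_q$ and $Y_{q+1}$.
\end{proposition}

\begin{proof}
Call a graded $S$-module \emph{negligible} if it vanishes in all large
degrees. If $E$ is finitely generated and $X'$ is negligible, then so
is $\Tor_p(E,X')$, because $E$ has a resolution by free modules of
finite rank. We disregard negligible modules below.

\emph{Step 1.} Let $E\ne0$ be a finitely generated graded module with
$\supp E\subset Z$. Suppose that
\begin{equation}\label{eq:dim}
p=0,\qquad\text{or}\qquad1\le p\le n-1\ \text{ and }\ 2\dim E\le n-p.
\end{equation}
We claim that $\Tor_p(E,X)$ is negligible, provided that the
coordinates are generic and each $\rho_i$ is small enough in comparison
with the preceding ones.

Put $m=n-p$ and $\pi(\xi)=(\xi_1,\dots,\xi_m)$. First we arrange that
\begin{equation}\label{eq:pi}
\pi(\zeta)\notin\R^m\qquad\text{for all nonzero }\zeta\in\supp E.
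\end{equation}
By ellipticity, $\Ima\zeta\ne0$ for such $\zeta$, which settles the
case $p=0$. For $p\ge1$, the set $\Ima(\supp E)\subset\R^n$ is a
semialgebraic cone of dimension at most $2\dim E\le m$. A generic
subspace of codimension $m$ meets it only at the origin. So
\eqref{eq:pi} holds for an open dense set of coordinate systems.

By \eqref{eq:pi}, the cone $\supp E$ meets $\pi^{-1}(0)$ only at $0$.
Hence $S/\operatorname{Ann}E$ is finite over
$S'=\C[\xi_1,\dots,\xi_m]$. It follows that for $j=1,\dots,p$ the ideal
$\operatorname{Ann}E$ contains a homogeneous polynomial
$Q_j\in S'[\xi_{m+j}]$, monic in $\xi_{m+j}$. The zero set of
$S'\cap\operatorname{Ann}E$ is $\pi(\supp E)$, which has no nonzero
real points. So this ideal contains homogeneous polynomials $g_l$ of
one degree without common real zeros other than $0$. Then
$Q_0=\sum\bar g_lg_l$, where the bar conjugates the coefficients, lies
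in $\operatorname{Ann}E$ and is elliptic in $m$ variables.

Put $X_0=X$ and $X_{j+1}=\ker(Q_j\colon X_j\to X_j)$. The map
$Q_j\colon X_j\to X_j$ is onto in large degrees. For $j=0$ this is
Lemma \ref{lem:ell}. For $j\ge1$ it is Lemma \ref{lem:cauchy}, because
$Q_0,\dots,Q_{j-1}$ do not contain $\xi_{m+j}$. Since $Q_j$ acts by
zero on $\Tor(E,\cdot)$, the long exact sequences give, in large
degrees and up to shifts of grading, embeddings
\[\Tor_p(E,X_0)\subset\Tor_{p-1}(E,X_1)\subset\dots\subset
E\otimes_SX_p.\]
On the last module $Q_p$ is zero and is onto in large degrees. This
proves the claim. Finitely many pairs $(E,p)$ can be treated at once:
choose coordinates generic for all of them, and then choose
$\rho_1,\rho_2,\dots$ one after another.

\emph{Step 2.} Let $C^\bullet$ be the complex of free modules dual to
the resolution \eqref{eq:res}. The component of degree $a$ of
$C^\bullet\otimes_SX$ is the complex of the spaces
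$(X^{a+o_i})^{l_i}$ with the differentials $\Delta_i^0$. The cohomology
modules $E^j=\Ext^j_S(M,S)$ of $C^\bullet$ are supported in $Z$. As for
any finitely generated module over a polynomial ring,
$\dim E^j\le n-j$, and $E^j=0$ for $j>n$. There is a spectral sequence
\[\Tor_p(E^j,X)\ \Longrightarrow\ H^{j-p}(C^\bullet\otimes_SX).\]
In total degree $q$ its nonzero terms have $j=q+p\le n$, so that
$p\le n-1$. Let $p\ge1$. If $2q+1\ge n$, then
\[2\dim E^{q+p}\le2(n-q-p)\le n-p.\]
If $q\ge\dim Z$, then
\[2\dim E^{q+p}\le\dim Z+(n-q-p)\le n-p.\]
Thus \eqref{eq:dim} always holds, and $H^q(C^\bullet\otimes_SX)$ is
negligible by Step 1. The same applies to $q+1$, which also satisfies
the hypothesis.

\emph{Step 3.} As in Step 1, the annihilator of $M$ contains a
homogeneous polynomial $Q$, of some degree $r\ge1$, that is elliptic in
all $n$ variables. Multiplication by $Q$ is homotopic to zero on the
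resolution \eqref{eq:res}. Hence $Q=\Delta^0H+H\Delta^0$, where
$H\colon P_i\to P_{i-1}$ is homogeneous of order $r-k_{i-1}$ with
constant coefficients.

Let $i=q$ or $q+1$, and let $f\in Y_i$ satisfy $\Delta^0_if=0$. By
Lemma \ref{lem:ell}, $f=Qv$ for some $v$ with components in
$X^{a+o_i-r}_{\kappa-o_i+r}$. Then $Hv\in Y_{i-1}$ and
\[f-\Delta^0_{i-1}Hv=H\Delta^0_iv.\]
Since $Q\Delta^0_iv=0$, the interior estimates show that $\Delta^0_iv$
has components in $X^{a+o_{i+1}-r}$. So $H\Delta_i^0v$ is a cocycle
with components in $X^{a+o_i}$. By Step 2 it is the image of an element
of $(X^{a+o_{i-1}})^{l_{i-1}}\subset Y_{i-1}$.
\end{proof}

\subsection{Solutions with compact support}
We now turn to the material for the counterexamples.

\begin{lemma}[after Pli\'s]\label{lem:plis}
There exist a nonzero $\phi\in C_0^\infty(\C)$ and a differential
operator $W$ of order at most $5$ with smooth coefficients such that
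$\p_{\bar z}^6\phi=W\phi$.
\end{lemma}

\begin{proof}
Put $z=e^{-t-i\theta}$, so that the unit disc is $t>0$, and let
\[\mathcal P=(\p_t+i\p_\theta)^6-(-i\p_\theta)^4
+t^{24}(-i\p_\theta)^5.\]
Since $\p_t+i\p_\theta=-2\bar z\p_{\bar z}$, the principal part of
$\mathcal P$ is $(2\bar z)^6\p_{\bar z}^6$. For $t>0$ we also use the
variable $s=t^{-12}$. Below, $j$ is a large integer, and positive
constants $c$, $C$ do not depend on $j$.

\emph{Step 1.} The function $u_j=e^{j^2(t+i\theta)}g_j(t)$ satisfies
$\mathcal Pu_j=0$ if
\[g_j^{(6)}=\mu_j^6\,g_j,\qquad\mu_j^6=j^8(1-j^2/s^2).\]
We consider it on the interval $j+\frac32\le s\le j+\frac72$. There
$\mu_j$ is positive and decreasing in $t$, and
\begin{equation}\label{eq:mu}
\mu_j=(2(s-j))^{1/6}j^{7/6}\bigl(1+O(1/j)\bigr),\qquad
-\frac{dt}{ds}=\frac{j^{-13/12}}{12}\bigl(1+O(1/j)\bigr).
\end{equation}
Let $t_*$ be the least value of $t$ on this interval. Take the solution
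with $g_j^{(l)}(t_*)=c_j\mu_j(t_*)^l$ for $0\le l\le5$, where $c_j>0$
will be chosen later. These six derivatives remain positive. The
functions
\[y_l=c_j^{-1}g_j^{(l)}\mu_j^{-l}\exp\Bigl(-\int_{t_*}^t\mu_j\,dt\Bigr)\]
equal $1$ at $t_*$ and satisfy
\[y_l'=\mu_j(y_{l+1}-y_l)-l\,(\mu_j'/\mu_j)\,y_l,\qquad
0\le l\le5,\quad y_6=y_0.\]
As $\mu_j'\le0$, the function $\min_ly_l$ does not decrease, while the
logarithmic derivative of $\max_ly_l$ is at most $-5\mu_j'/\mu_j$. By
\eqref{eq:mu}, $1\le y_l\le C$. Together with the equation for $g_j$,
this gives
\begin{equation}\label{eq:wkb}
\log\abs{u_j}=\log c_j+j^2t+\int_{t_*}^t\mu_j\,dt+O(1),\qquad
\abs{\p^\alpha u_j}\le C_\alpha j^{C_\alpha}\abs{u_j}.
\end{equation}

\emph{Step 2.} Fix a large $j_0$. Choose the constants $c_j$,
$j\ge j_0$, successively so that $\abs{u_{j+1}}=\abs{u_j}$ at $s=j+3$.
On the interval $I_j=\{j+\frac52\le s\le j+\frac72\}$ both functions
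are defined. By \eqref{eq:wkb},
$\log\abs{u_{j+1}/u_j}=h(s)+O(1)$ there, where $h(j+3)=0$ and
\[\frac{dh}{ds}=\bigl(\mu_j-\mu_{j+1}-(2j+1)\bigr)
\Bigl(-\frac{dt}{ds}\Bigr)\ge cj^{1/12}.\]
The inequality follows from \eqref{eq:mu}, which gives
$\mu_j-\mu_{j+1}\ge cj^{7/6}$. Consequently
\begin{equation}\label{eq:dom}
\begin{aligned}
\abs{u_{j+1}/u_j}&\le Ce^{-cj^{1/12}}&&\text{on the first quarter of }I_j,\\
\abs{u_j/u_{j+1}}&\le Ce^{-cj^{1/12}}&&\text{on the last quarter of }I_j.
\end{aligned}
\end{equation}
Let $m_j$ be the value of $\abs{u_j}$ at $s=j+2$. Since
$\p_t\log\abs{u_j}\ge j^2$, we have $m_{j+1}\le m_je^{-cj^{11/12}}$.
Moreover, $\abs{u_j}+\abs{u_{j+1}}\le Cm_j$ on $I_j$.

Take $\chi\in C_0^\infty((\frac32,\frac72))$ with $0\le\chi\le1$ and
$\chi=1$ on $[\frac74,\frac{13}4]$. Put
\[\phi=\sum_{j\ge j_0}\chi(s-j)\,u_j\qquad\text{for }s>j_0+2.\]
On $I_j$ only the terms with indices $j$ and $j+1$ are present, and
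every derivative of $\phi$ is $O(j^Cm_j)$. Thus $\phi$ extends smoothly
by zero to $t\le0$. On the middle half of $I_j$ we have
$\mathcal P\phi=0$. On the first quarter,
\[\phi=u_j+\chi(s-j-1)u_{j+1},\qquad
\mathcal P\phi=[\mathcal P,\chi(s-j-1)]u_{j+1}.\]
By \eqref{eq:wkb} and \eqref{eq:dom}, $\abs\phi\ge\frac12\abs{u_j}$
there, and every derivative of $\beta=\mathcal P\phi/\phi$ is
$O(j^Ce^{-cj^{1/12}})$. The last quarter is treated in the same way,
with $u_j$ and $u_{j+1}$ interchanged. Extended by zero, $\beta$ is
smooth, also across $t=0$, and $\mathcal P\phi=\beta\phi$. So we have
an equation of the required form outside the disc $s\le j_0+2$.

\emph{Step 3.} For $j_0+2<s<j_0+\frac52$ we have
$\phi=u_{j_0}=\bar z^{\,\nu}h_0(\abs z)$, with $\nu=j_0^2$ and $h_0>0$.
Extend $h_0$ inward as a smooth positive function equal to $1$ near
$0$. Then subtract $\varepsilon\vartheta$ from
$\bar z^{\,\nu}h_0$, where $\vartheta$ is a bump function, supported
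where $h_0=1$ and equal to $1$ near $0$. For small $\varepsilon>0$ the
zeros of the resulting function $\phi$ in the disc $s<j_0+\frac52$ are
those of $\bar z^{\,\nu}-\varepsilon$. Hence $\phi$ and
$\p_{\bar z}\phi$ have no common zero in this disc, and
$\p_{\bar z}^6\phi$ is their linear combination with smooth
coefficients. A partition of unity joins the two equations.
\end{proof}

\begin{proposition}\label{prop:disc}
There is a constant nilpotent $21\times21$ matrix $N$ with the
following property. For every open disc $D\subset\C$ there exist a
smooth matrix function $V$ and a smooth column $\Phi$, both compactly
supported in $D$, such that $\int\abs\Phi^2=1$ and
\begin{equation}\label{eq:orth}
\int\Phi^T(\p_{\bar z}+N\p_z+V)\,u=0\qquad\text{for all smooth }u.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi$ have the components $\Phi_{ab}=\p_{\bar z}^a\p_z^b\phi$,
$a+b\le5$. They satisfy
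\[\p_{\bar z}\Phi_{ab}=\Phi_{a+1,b}\quad(a+b<5),\qquad
\p_{\bar z}\Phi_{ab}=\p_z\Phi_{a+1,b-1}\quad(a+b=5,\ b>0),\]
and $\p_{\bar z}\Phi_{50}=W\phi$ is a linear combination of the
components. This system has the form
$(\p_{\bar z}+N^T\p_z-V^T)\Phi=0$ with $N$ nilpotent, which is
equivalent to \eqref{eq:orth}. We may cut off $V$ outside $\supp\Phi$.
A translation and a real dilation move both supports into $D$. They
change $V$, but not $N$.
\end{proof}

\section{Applications to the local cohomology of elliptic systems}
\label{sec:appl}

\subsection{Main theorems}

\begin{theorem}\label{thm:van}
Let \eqref{eq:cc} be an elliptic compatibility complex with smooth
coefficients in $n$ variables, and let $q\ge1$. If $2q+1\ge n$ or
$q\ge\dim Z_x$, then $\Hl^q_x=0$.
\end{theorem}

\begin{proof}
Take $x=0$, and let $\Delta^0_i$ be the principal part of $\Delta_i$
with coefficients frozen at $0$. Choose coordinates and spaces $Y_i$ by
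Proposition \ref{prop:const}. If $\Delta_i=\sum c_\alpha(x)\p^\alpha$,
put
\[\Delta_i^\varepsilon=\sum\varepsilon^{k_i-\abs\alpha}
c_\alpha(\varepsilon x)\,\p^\alpha.\]
These operators form the complex obtained from \eqref{eq:cc} by a
dilation. The norm of
$\Delta^\varepsilon_i-\Delta^0_i\colon Y_i\to Y_{i+1}$ is
$O(\varepsilon)$.

By Proposition \ref{prop:const}, the images of $\Delta^0_{q-1}$ and
$\Delta^0_q$ are closed, so the open mapping theorem applies to both.
Let $f\in Y_q$ and $\Delta^\varepsilon_qf=0$. Then
$\norm{\Delta^0_qf}\le C\varepsilon\norm f$, and there is $g\in Y_q$
with $\Delta^0_qg=\Delta^0_qf$ and $\norm g\le C\varepsilon\norm f$.
Next, $f-g=\Delta^0_{q-1}u_1$ with $\norm{u_1}\le C\norm f$. The
remainder
\[f-\Delta^\varepsilon_{q-1}u_1
=g+(\Delta^0_{q-1}-\Delta^\varepsilon_{q-1})u_1\]
is again annihilated by $\Delta_q^\varepsilon$. For small $\varepsilon$
its norm is at most $\frac12\norm f$. Iterating, we find
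$u\in Y_{q-1}$ with
\begin{equation}\label{eq:sol}
\Delta^\varepsilon_{q-1}u=f,\qquad\norm u\le C\norm f,
\end{equation}
where $C$ does not depend on $\varepsilon$.

After a dilation with small $\varepsilon$, any germ of a smooth cocycle
is smooth on $\bar\Omega$ and so belongs to $Y_q$. It remains to apply
\eqref{eq:sol} and Lemma \ref{lem:reg}.
\end{proof}

\begin{corollary}\label{cor:jets}
Suppose that $n\le3$ or $\dim Z_x\le1$. Then the Poincar\'e lemma holds
at $x$ in all positive degrees. Moreover, every finite jet at $x$ of a
formal solution of $\Delta_0u=0$ is the jet of a smooth local solution.
\end{corollary}

\begin{proof}
Only the second statement needs proof. Fix $l$, and let $\Pi$ be the
space of polynomial solutions of $\Delta^0_0u=0$ of degree at most $l$.
The lowest term of a formal solution of $\Delta_0u=0$ solves
$\Delta_0^0u=0$. So the $l$-jets of formal solutions form a space of
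dimension at most $\dim\Pi$. Use \eqref{eq:sol} with $q=1$ and
$\kappa>l$. For each element $\varpi$ of a basis of $\Pi$ we get $v$
with $\Delta_0^\varepsilon v=\Delta_0^\varepsilon\varpi$ and
$\norm v=O(\varepsilon)$. The solutions $\varpi-v$ are smooth by
ellipticity, and for small $\varepsilon$ their $l$-jets at $0$ are
independent. Hence the $l$-jets of smooth solutions fill the whole
space.
\end{proof}

Both bounds in Theorem \ref{thm:van} are attained.

\begin{theorem}\label{thm:non}
Let $q\ge1$ and $n\ge2q+2$. There is an involutive elliptic operator of
first order on $\R^n$, with smooth coefficients and with
$\dim Z_x=q+1$, for which $\Hl^q_0$ is infinite-dimensional. Its
coefficients agree with constants to infinite order at the origin.
\end{theorem}

\begin{proof}
Choose disjoint discs $D_j\subset\C\setminus\{0\}$ that shrink to $0$.
Let $V_j$, $\Phi_j$ be given by Proposition \ref{prop:disc} for $D_j$.
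Choose positive integers $\nu_j$ so large that the $C^j$-norm of
$V_j/\nu_j$ is at most $2^{-j}$. Then
\[A(z)=\sum_jV_j(z)/\nu_j\]
is smooth and flat at $0$, and $\nu_jA=V_j$ on $D_j$.

Let the unknown function take values in $(\C^{21})^{\otimes q}$. Take
the operators \eqref{eq:kos} with
\begin{equation}\label{eq:ex}
\nabla_a=\p_{\bar z_a}+N_a\p_{z_a}+A_a(z_a)\,w\p_w,\qquad1\le a\le q,
\end{equation}
where $N_a$ and $A_a$ denote $N$ and $A$ acting on the $a$-th tensor
factor. All these operators commute, so Lemma \ref{lem:kos} applies.

Put $\Psi_j=\Phi_j(z_1)\otimes\dots\otimes\Phi_j(z_q)$. For a smooth
function $g$ defined near $0$ and for large $j$, set
\[\lambda_j(g)=\frac1{\nu_j!}\int_{\C^q}\Psi_j^T\,
\bigl(\p_w^{\nu_j}g\bigr)\big|_{w=0,\,y=0}.\]
At $w=0$ one has $\p_w^\nu(w\p_wg)=\nu\,\p_w^\nu g$ for every smooth
$g$. Hence \eqref{eq:orth}, applied in the variable $z_a$, yields
\begin{equation}\label{eq:lam}
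\lambda_j(\nabla_ag)=0,\qquad1\le a\le q.
\end{equation}

Choose $\varepsilon_j>0$ so small that, for every bounded sequence
$s=(s_j)$, the series
\begin{equation}\label{eq:f}
f_s=\sum_js_j\,\varepsilon_j\,\bar\Psi_j\,w^{\nu_j}
\end{equation}
converges with all derivatives on compact sets. The function $f_s$ is
holomorphic in $w$ and independent of $y$. So
$f_s\,\mathbf e_1\wedge\dots\wedge\mathbf e_q$ is a cocycle of the
Koszul complex. If it is a coboundary near $0$, then
$f_s=\sum_{a\le q}\nabla_ag_a$ there for some smooth $g_a$. By
\eqref{eq:lam}, $s_j\varepsilon_j=\lambda_j(f_s)=0$ for all large $j$.
Thus $\Hl^q_0$ contains the quotient of the space of bounded sequences
by the subspace of finitely supported ones.
\end{proof}

\begin{corollary}
Spencer's conjecture is true for $n\le3$ and false for every $n\ge4$.
\qed
\end{corollary}

For $q=1$ and $n=4$ the counterexample is the elliptic system
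\[\p_{\bar z}u+N\p_zu+A(z)\,w\p_wu=f_s,\qquad\p_{\bar w}u=0.\]
It satisfies its compatibility condition. If infinitely many $s_j$ are
nonzero, it has no solution near the origin, not even in distributions,
by Lemma \ref{lem:reg}.

\subsection{Example: Formal solutions without smooth ones}
The next example shows that the second statement of Corollary
\ref{cor:jets} also breaks down for $n=4$, and that the bad points can
fill a set of positive measure. Let $K_0\subset\R$ be a Cantor set,
possibly of positive length, and let $K=K_0+iK_0\subset\C$.

\begin{theorem}
There is an involutive elliptic system of first order
$\nabla_1u=\p_{\bar w}u=0$ on $\C^2$ such that at every point
$x\in K\times\C$
\begin{enumerate}
\item the space of formal solutions is infinite-dimensional;
\item every smooth solution defined near $x$ has zero Taylor series at
$x$;
\item $\Hl^1_x\ne0$.
\end{enumerate}
\end{theorem}

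\begin{proof}
Choose disjoint discs $D_j$ whose closures miss $K$, points
$w_j\in\C$, and indices $i_j\in\{1,\dots,21\}$ with the following
property. For each $i$, every neighborhood of every point of
$K\times\C$ contains $D_j\times\{w_j\}$ for infinitely many $j$ with
$i_j=i$. Since $K$ is closed and nowhere dense, this can be done by
induction along a countable base of open sets. Take $V_j$, $\Phi_j$
from Proposition \ref{prop:disc} and put
\begin{gather*}
\nabla_1u=\p_{\bar z}u+N\p_zu+\sum_j\nu_j^{-1}V_j\,(w-w_j)\p_wu
+\sum_jb_ju^{i_j},\\
b_j=\varepsilon_j\bar\Phi_j(z)(w-w_j)^{\nu_j},
\end{gather*}
where $u^i$ is the $i$-th component of $u$. We take $\nu_j$ so large,
and then $\varepsilon_j>0$ so small, that the coefficient series and
the series $\sum jb_j$ converge with all derivatives on compact sets.
The coefficients are holomorphic in $w$, so Lemma \ref{lem:kos}
applies. Both sums are flat on $K\times\C$. Hence every vector
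polynomial in $w$ is a formal solution at $x$, which proves (1).

Suppose that $\nabla_1u=\sum s_jb_j$ near $x$, where $s_j=0$ for all
$j$ or $s_j=j$ for all $j$. Apply $\p_w^{\nu_j}$, set $w=w_j$, and
integrate against $\Phi_j^T$. By \eqref{eq:orth} we get
\[\int\abs{\Phi_j(z)}^2\,u^{i_j}(z,w_j)=s_j\]
whenever $D_j\times\{w_j\}$ lies in the domain of $u$. The left-hand
side is a mean value of $u^{i_j}$ over $D_j\times\{w_j\}$. For $s_j=j$
this contradicts the boundedness of $u$ near $x$, and (3) follows. For
$s_j=0$ it shows that $u$ vanishes on $K\times\C$ near $x$. As $K_0$
has no isolated points, all derivatives of $u$ vanish there too. This
gives (2).
\end{proof}

\subsection{Example: Conservation laws}
Return to \eqref{eq:ex} with $q=1$, $n=4$, and consider the adjoint
system
\begin{equation}\label{eq:adj}
\p_{\bar z}\psi+N^T\p_z\psi+A^T\p_w(w\psi)=0,\qquad\p_{\bar w}\psi=0.
\end{equation}
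It is elliptic and involutive by Lemma \ref{lem:kos}. According to
\cite[\S2.3]{Verb}, the horizontal cohomology of a linear system, in
the part linear in the unknowns, is the homology of the adjoint
compatibility complex. So the linear conservation laws of
\eqref{eq:adj} form the first cohomology of the Koszul complex of
Theorem \ref{thm:non}. If $A$ were analytic, they would all be locally
trivial. For our $A$, the functions \eqref{eq:f} give the horizontal
forms
\[\omega_s=\psi^Tf_s\;dz\wedge d\bar z\wedge dw,\]
which are closed on \eqref{eq:adj} because $\psi$ and $f_s$ are
holomorphic in $w$.

\begin{proposition}
The coefficients of $\omega_s$ are flat at the origin. Nevertheless, if
infinitely many $s_j$ are nonzero, the conservation law $\omega_s$ is
nontrivial over every neighborhood of the origin.
\end{proposition}

\begin{proof}
The flatness is clear from \eqref{eq:f}. The function
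$\psi_j=\Phi_j(z)\,w^{-\nu_j-1}$ is a smooth solution of
\eqref{eq:adj} outside the compact set $\supp\Phi_j\times\{0\}$. Take a
small bidisc $\abs z,\abs w\le\delta$, and let $j$ be so large that
$\bar D_j\subset\{\abs z<\delta\}$. Evaluate $\omega_s$ on $\psi_j$ and
integrate over the boundary of the bidisc. The face $\abs z=\delta$
contributes nothing, and the face $\abs w=\delta$ contributes
$\pm4\pi s_j\varepsilon_j$. For a trivial conservation law the integral
would vanish by the Stokes formula.
\end{proof}

Thus the obstructions in Theorem \ref{thm:non} are periods of
horizontal cohomology classes on solutions with compact singularities.
Such solutions are excluded for the Cauchy--Riemann equations in $\C^2$
by Hartogs' theorem.

\begin{remark}
In the examples above the Poincar\'e lemma is shown to fail on nowhere
dense sets. We do not know whether it holds on a dense open set for
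every elliptic compatibility complex.
\end{remark}

\end{document}
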